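\documentclass{amsart}
\usepackage{amssymb}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gm}{\mathbb{G}_{\textup{m}}}
\newcommand{\fgm}{\widehat{\mathbb{G}}_{\textup{m}}}
\newcommand{\fE}{\widehat{E}}
\newcommand{\fG}{\widehat{G}}
\newcommand{\rE}{\widetilde{E}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\hQ}{\widehat{\Q}}
\newcommand{\pair}[1]{\langle #1 \rangle}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
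\newcommand{\Fr}{\operatorname{Fr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Non-degeneracy of $p$-adic heights]{Non-degeneracy of $p$-adic heights in ring class towers of conductor prime to $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:intro}

Schneider~\cite{Sch82} and Mazur and Tate~\cite{MT83} attached a canonical $p$-adic height pairing to an abelian variety over a number field with good ordinary reduction above $p$. For a Jacobian, the comparison theorems of Coleman~\cite{Col91} and Besser~\cite{Bes04} identify it with the pairings of Coleman--Gross~\cite{CG89} and of Nekov\'a\v r~\cite{Nek93}, formed with the unit root subspaces. The main open question about this pairing is Schneider's conjecture, that it is non-degenerate when the idele class character is the cyclotomic one. Until this is known, a $p$-adic Gross--Zagier formula may read $0=0$.

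With complex multiplication there are non-vanishing theorems, due to Bertrand~\cite{Ber82} for elliptic curves and to Burungale and Disegni~\cite{BuDi20} for almost all anticyclotomic twists of certain abelian varieties. At a prime of multiplicative reduction, Disegni~\cite{Dis23} obtained non-degeneracy for almost all twists of $p$-power conductor when the family contains an exceptional zero. For a curve without complex multiplication at a good ordinary prime, the cases we know of in the literature come from checking one height or one Iwasawa invariant and propagating the result by congruences.

We prove Schneider's conjecture for all but finitely many twists in an anticyclotomic tower of conductor \emph{prime to} $p$, under a congruence condition on $a_p$. For $p=3$ the condition holds for every ordinary curve. To state the result we fix the following data.
\begin{itemize}
\item An elliptic curve $E/\Q$ of conductor $N$. After an isogeny we assume that it has an optimal parametrization $\pi:X_0(N)\to E$, with $\pi(\infty)=0$.
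\item An odd prime $p\nmid N$ such that $E[p]$ is irreducible and
\begin{equation}\label{anom}
 a_p\equiv\pm1\pmod p\;.
\end{equation}
\item An imaginary quadratic field $K$, of discriminant $D$, in which $p$ is inert and all primes dividing $N$ split, and an ideal $\gn$ with $\O_K/\gn\cong\Z/N$.
\item A prime $\ell\nmid NDp$.
\end{itemize}

For $c$ prime to $N$ let $\O_c=\Z+c\O_K$ and let $K[c]$ be its ring class field. The isogeny $\C/\O_c\to\C/(\gn\cap\O_c)^{-1}$ is a point $x_c\in X_0(N)(K[c])$, and $y_c=\pi(x_c)$ is the Heegner point of conductor $c$. For a $\overline{\Q}_p$-valued ring class character $\chi$ of conductor $c$ put $y_\chi=\sum_\sigma\chi(\sigma)\sigma y_c$ and
\begin{equation*}
 h(\chi)=\frac{\pair{y_\chi,y_{\chi^{-1}}}_{K[c]}}{[K[c]:K]}
 =\sum_{\sigma\in\Gal(K[c]/K)}\chi(\sigma)\pair{\sigma y_c,y_c}_{K[c]}\;.
\end{equation*}
Here $\pair{~,~}$ is the cyclotomic height pairing, normalized as in Section~\ref{sec:height}.

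\begin{theorem}\label{mainthm}
We have $h(\chi)\ne0$ for all but finitely many ring class characters $\chi$ of $\ell$-power conductor. More precisely, there is $\nu\in\{-1,0\}$, depending only on $E/\Q_p$, such that $\ord_p h(\chi)=\nu$ for all but finitely many such $\chi$.
\end{theorem}

Nothing is assumed about the rank of $E(K)$, the class number of $K$ or the tame part of $\chi$, and no height has to be computed. The theorem has the following consequences.

\begin{corollary}\label{cor1}
Suppose that $E$ has no complex multiplication.
\begin{enumerate}
\item The rank of $E(K[\ell^n])$ is $[K[\ell^n]:K]+O(1)$, while the kernel of the height pairing on $E(K[\ell^n])\otimes\Q_p$ has bounded dimension.
\item For $\chi$ of conductor $\ell^n$ let $E_\chi/K$ be the isogeny factor of the Weil restriction of $E$ from $K[\ell^n]$ which belongs to the $\Q$-conjugates of $\chi$. For all but finitely many $\chi$, the abelian variety $E_\chi$ has rank $\dim E_\chi$ and satisfies Schneider's conjecture.
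\item For all but finitely many $\chi$, the cyclotomic $p$-adic $L$-function of $E/K$ twisted by $\chi$ has a simple zero at the centre. Moreover, the $p^\infty$-Selmer group of $E_\chi$ over the cyclotomic $\Z_p$-extension of $K$ is cotorsion, as conjectured by Mazur~\cite{Maz72}.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor2}
For all but finitely many $\chi$ of $\ell$-power conductor, we have $h(\chi\xi)\neq0$ for all but finitely many characters $\xi$ of finite order of the anticyclotomic $\Z_p$-extension of $K$.
\end{corollary}

The last statement is the non-vanishing of the $\Lambda$-adic height of Heegner points, expected since~\cite{PR87,MR02}, on almost every branch $\chi$.

These results fall short of Schneider's conjecture in two ways. The finite exceptional set is not determined, so we learn nothing about $E(\Q)$ itself. Also, the method needs \eqref{anom}.

Here is the idea. Condition \eqref{anom} says that $E$ is anomalous over $\F_{p^2}$. It is classical that heights can have denominators at such primes (see~\cite{Maz72,MT83,MST06}, and~\cite{BCMR} for related local phenomena in anticyclotomic heights). In Section~\ref{sec:height} we note that the height modulo $p\Z_p$ involves only the places above $p$. In Section~\ref{sec:local} we show that the leading term of the local height at such a place is non-zero and is a product of two linear forms on $E(K_p)/p$. It is then enough to show that no non-zero linear form kills $y_\chi$. Such a form depends on points modulo $p^2$. In Section~\ref{sec:quat} we turn it into a non-zero mod $p$ eigenform on a definite quaternion algebra, and in Section~\ref{sec:sums} we prove that the character sums of such an eigenform do not vanish. That section follows the method of Vatsal~\cite{Vat03} and Cornut~\cite{Cor02} (see also~\cite{CH18}), including a trace argument which goes back to Washington~\cite{Was78}. The proofs are completed in Section~\ref{sec:end}.

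\section{The canonical height pairing}
\label{sec:height}

We use the description of the pairing by biextensions~\cite{MT83}. Let $\rho$ be the $\Q_p$-valued idele class character of $\Q$ whose component at $p$ is the logarithm with $\log p=0$. For a number field $H$ let $\rho_v$ be the local components of $\rho\circ N_{H/\Q}$. They all take values in $p\Z_p$, and for $v|p$ we have $\rho_v=\Tr_{H_v/\Q_p}\circ\log$.

Let $\PP$ be the Poincar\'e biextension of $E\times E$ by $\gm$. A $\rho_v$-splitting is a map $\psi_v:\PP(H_v)\to\Q_p$ which is additive for both partial group laws and satisfies $\psi_v(ab)=\rho_v(a)+\psi_v(b)$ for $a\in H_v^\times$. The canonical splitting is the unique one with the following property.
\begin{itemize}
\item If $v\nmid p$ is finite, let $\mathcal{E}$ be the N\'eron model. Then $\PP$ extends to $\mathcal{E}^0\times\mathcal{E}$, and $\psi_v$ vanishes on the integral points of this extension.
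\item If $v|p$, let $\fE$ be the formal group. The formal completion $\widehat{\PP}$ is a biextension of $\fE\times\fE$ by $\fgm$. As $E$ is ordinary it has a unique trivialization $\widehat{\PP}\to\fgm$, and on $\widehat{\PP}(\O_{H_v})$ the map $\psi_v$ is this trivialization followed by $\rho_v$.
\end{itemize}
The height pairing is $\pair{x,y}_H=\sum_v\psi_v(b)$, summed over the finite places, for any $b\in\PP(H)$ above $(x,y)$. It is symmetric and Galois invariant. For a finite extension $H'/H$ we have
\begin{equation}\label{proj}
 \pair{x,y}_{H'}=\pair{x,\Tr_{H'/H}y}_H\qquad(x\in E(H),\ y\in E(H'))\;.
\end{equation}

\begin{definition}
For $x,y\in E(H_v)$ let $\beta_v(x,y)\in\Q_p/p\Z_p$ be the class of $\psi_v(b)$, where $b\in\PP(H_v)$ is any point above $(x,y)$.
\end{definition}

This does not depend on $b$, because $\rho_v$ takes values in $p\Z_p$. The pairing $\beta_v$ is biadditive. By the uniqueness of $\psi_v$ it is symmetric and compatible with isomorphisms of local fields. It vanishes if $v\nmid p$ and $x\in\mathcal{E}^0(\O_{H_v})$, and also if $v|p$ and both $x$ and $y$ lie in the formal group.

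\begin{lemma}\label{onlyp}
Let $c$ be prime to $N$ and let $x,y$ be conjugates of $y_c$ over $K$. Then
\begin{equation*}
 \pair{x,y}_{K[c]}\equiv\sum_{v|p}\beta_v(x,y)\pmod{p\Z_p}\;.
\end{equation*}
\end{lemma}
\begin{proof}
We must show that $\beta_v(x,y)=0$ when $v$ lies above a prime $q|N$. The argument is that of~\cite[III.3]{GZ86}. Since $q$ splits in $K$, a conjugate of $x_c$ is an isogeny between curves with ordinary reduction at $v$, and the $q$-part of its kernel is either multiplicative or \'etale. It therefore reduces to an ordinary point on the component of $X_0(N)_{\F_q}$ which contains $\infty$, or on the one which contains $0$. With their supersingular points removed, these two components are connected and lie in the smooth locus of $X_0(N)_{\Z_q}$. By the N\'eron property, $x$ or $x-\pi(0)$ lies in $\mathcal{E}^0$.

The point $\pi(0)\in E(\Q)$ is torsion by the Manin--Drinfeld theorem. Its order is prime to $p$ because $E[p]$ is irreducible. Hence $\beta_v(x,y)$ is killed by an integer prime to $p$, and so it vanishes.
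\end{proof}

\section{The local height at an anomalous place}
\label{sec:local}

Let $L=K_p$ be the unramified quadratic extension of $\Q_p$, let $\Fr$ be its non-trivial automorphism and let $k$ be its residue field. Write $W$ for the Witt vectors of $\overline{k}$ and $\rE$ for the reduction of $E$. Put
\begin{equation*}
 m=\#\rE(k)=(p+1-a_p)(p+1+a_p)\;.
\end{equation*}
By \eqref{anom} exactly one of the two factors is divisible by $p$, and by the Hasse bound it is smaller than $p^2$. Thus $\ord_p m=1$, and the group $\rE(\overline{k})[p]$, of order $p$, is contained in $\rE(k)$.

Let $\beta:E(L)\times E(L)\to\Q_p/p\Z_p$ be the pairing of the previous section, and let $\psi$ be the splitting which defines it. Since $mE(L)\subset\fE(\O_L)$ we have $m^2\beta=0$, so $\beta$ takes values in $p^{-1}\Z_p/p\Z_p$.

\begin{proposition}\label{pole}
The pairing $\beta$ is not zero.
\end{proposition}
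\begin{proof}
Let $F$ and $V$ be the Frobenius and Verschiebung isogenies of $\rE$, both of degree $p$. The kernel of $V$ is $\rE(\overline{k})[p]$. So $V$ is not injective on the finite group $\rE(k)$, and hence not surjective. Choose $y\in E(L)$ whose reduction $\tilde y$ is not in $V\rE(k)$.

The restriction of $\PP$ to $E\times\{y\}$ is an extension $G_y$ of $E$ by $\gm$ over $\O_L$. Multiplication by $m$ in the second variable is a homomorphism $G_y\to G_{my}$ which is the $m$th power on $\gm$. As $my$ lies in the formal group, the trivialization of $\widehat{\PP}$ gives a retraction $\fG_{my}\to\fgm$. The composition is a homomorphism of formal groups $\lambda:\fG_y\to\fgm$, defined over $\O_L$. It is the $m$th power on $\fgm$, and
\begin{equation}\label{psilam}
 m\,\psi(b)=\Tr_{L/\Q_p}\log\lambda(b)\qquad(b\in\fG_y(\O_L))\;.
\end{equation}

Over $W$ the formal group $\fG_y$ is a torus. Its character group has a $\Z_p$-basis $t,u$, where $u$ comes from an isomorphism $\fE\to\fgm$ and $t$ is the identity on $\fgm$. Hence $\lambda=t^mu^a$ for some $a\in\Z_p$.

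We claim that $a$ is a unit. If not, then $a/m\in\Z_p$, and $\lambda$ is the $m$th power of $t'=tu^{a/m}$. The character group is torsion free, so $t'$ is Galois invariant. It is therefore a retraction defined over $\O_L$. Its kernel provides a lifting of the finite group scheme $\ker F$ to $G_{\tilde y}$ over $k$. The quotient of $G_{\tilde y}$ by this lifting is an extension of $\rE$ by $\gm$, defined over $k$, whose pullback by $F$ is $G_{\tilde y}$. Since $V$ is dual to $F$, this means that $\tilde y\in V\rE(k)$, contrary to our choice.

Now let $b\in\fG_y(\O_L)$ lie above $x\in\fE(\O_L)$. Every $x$ has such a lift, by smoothness. As $t(b)\in1+pW$ and $p|m$, we have
\begin{equation*}
 \lambda(b)\equiv u(x)^a\pmod{p^2W}\;.
\end{equation*}
The map $u^a$ is an isomorphism of formal groups. So the $p^2$ classes of $x$ modulo $p^2$ give $p^2$ distinct values of $\lambda(b)$ in $(1+p\O_L)/(1+p^2\O_L)$, that is, all possible values. The trace $k\to\F_p$ is onto, so for some $b$ the right hand side of \eqref{psilam} has valuation $1$. Then $\psi(b)$ is a unit, and $\beta(x,y)\ne0$.
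\end{proof}

Define $\nu\in\{-1,0\}$ by requiring that the values of $\beta$ generate $p^\nu\Z_p/p\Z_p$.

\begin{corollary}\label{factor}
There are non-zero homomorphisms $r,s:E(L)\to\F_p$ and a sign $\delta$ such that $r\circ\Fr=\delta r$, $s\circ\Fr=\delta s$ and
\begin{equation*}
 p^{-\nu}\beta(x,y)\equiv r(x)s(y)+s(x)r(y)\pmod p\;.
\end{equation*}
\end{corollary}
\begin{proof}
The left hand side is a non-zero symmetric bilinear form on $E(L)/p$, invariant under $\Fr$. Let $r$ be the reduction map $E(L)\to\rE(k)/p\cong\F_p$. Then $r\circ\Fr=\delta r$ for some sign $\delta$. The kernel of $r$ on $E(L)/p$ is the image of $\fE(\O_L)$, so the form vanishes on $\ker r\times\ker r$. Since $p$ is odd, it equals $r\otimes s+s\otimes r$ for a unique $s$, and $s\neq0$. Invariance and uniqueness give $s\circ\Fr=\delta s$.
\end{proof}

\section{The connection with a definite quaternion algebra}
\label{sec:quat}

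Fix embeddings of $\overline{\Q}$ into $\C$ and $\overline{\Q}_p$. Since $p$ is inert in $K$, the elliptic curve $A=\C/\O_K$ has supersingular reduction $A_0$. It is the canonical lifting of $A_0$ in the sense of Gross~\cite{Gro86}, and in particular it has a model over $W$. The algebra $B=\End(A_0)\otimes\Q$ is the quaternion algebra ramified at $p$ and $\infty$, and it contains $K$. We write $\hB$, $\hK$, $\hQ$ for the finite adeles, $\nr$ for the reduced norm, and $\hB^1$ for the kernel of $\nr$.

For $q\ne p$ let $\Lambda_q=\O_{K,q}$ be the Tate module of $A$, so that $B_q=\End(\Lambda_q)\otimes\Q$. The maximal order of $B_p$ is $\O_B=\End(A_0[p^\infty])$. By~\cite[Proposition~3.3]{Gro86},
\begin{equation}\label{gross}
 \End_{W/p^j}(A[p^\infty])=\O_L+p^{j-1}\O_B\qquad(j\ge1)\;.
\end{equation}

We define a map $x:\hB^\times\to X_0(N)(W)$. Suppose first that $g_p\in\O_B^\times$. Identify the special fibre of $A[p^\infty]$ with $A_0[p^\infty]$ by means of $g_p$. By the Serre--Tate theorem this defines a lifting $A^{g_p}$ of $A_0$ to $W$. The lattices $g_q\Lambda_q\subset g_q\gn^{-1}\Lambda_q$, for $q\ne p$, are the Tate modules of two curves related to $A^{g_p}$ by quasi-isogenies of degree prime to $p$. We let $x(g)$ be the cyclic $N$-isogeny between them.

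An element $b\in B^\times\cap\O_B^\times$ lifts to a quasi-isogeny $A^{g_p}\to A^{bg_p}$ of degree prime to $p$, so $x(bg)=x(g)$. As $B^\times$ contains an element of reduced norm $p$, the map $x$ extends uniquely to a map on $B^\times\backslash\hB^\times$.

By construction, $x$ is right invariant under $\hQ^\times$, under $\O_{K,q}^\times$ for every $q$, under $\GL(\Lambda_q)$ for $q\nmid Np$, and under an open subgroup of $B_q^\times$ for $q|N$. By \eqref{gross}, its reduction modulo $p^j$ is also right invariant under $1+p^j\O_B$.

If $g_p=1$ then $x(g)$ is a CM point. The main theorem of complex multiplication says that it is defined over $K^{\mathrm{ab}}$ and that
\begin{equation}\label{cm}
 \sigma_t\,x(g)=x(tg)\qquad(t\in\hK^\times)\;,
\end{equation}
where $t\mapsto\sigma_t$ is the suitably normalized reciprocity map. Write $\O_K=\Z\vartheta+\Z$, use the basis $(\vartheta,1)$ of $\Lambda_\ell$ to identify $B_\ell$ with $M_2(\Q_\ell)$, and put
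\begin{equation*}
 g_n=\begin{pmatrix}\ell^n&0\\0&1\end{pmatrix}\in B_\ell^\times\;.
\end{equation*}
Then $x(g_n)=x_{\ell^n}$.

\begin{lemma}
The map $x$ takes values in $X_0(N)(\O_L)$.
\end{lemma}
\begin{proof}
If $g_p=1$ and $t\in K_p^\times=p^{\Z}\O_L^\times$, then $x(tg)=x(gt)=x(g)$. By \eqref{cm} the point $x(g)$ is fixed by the decomposition group at $p$, so it is $L$-rational. For general $g$ and any $j$ there is $b\in B^\times$ with $bg_p\in1+p^j\O_B$. Hence $x(g)$ is congruent modulo $p^j$ to a point of the first kind.
\end{proof}

\begin{definition}
Let $\MM$ be the space of functions $\Psi:B^\times\backslash\hB^\times/\hQ^\times\to\overline{\F}_p$ which are right invariant under some open subgroup and satisfy $T_q\Psi=a_q\Psi$ for almost all primes $q$. Here $T_q\Psi(g)=\sum_\gamma\Psi(g\gamma)$, where the elements $\gamma\in B_q^\times$ are chosen so that $\gamma\Lambda_q$ runs over the $q+1$ sublattices of index $q$ in $\Lambda_q$.
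\end{definition}

The space $\MM$ is stable under the right translations $R(g')\Psi(g)=\Psi(gg')$.

\begin{proposition}\label{eigen}
Let $\varphi:E(L)\to\F_p$ be a non-zero homomorphism. Then $\Phi=\varphi\circ\pi\circ x$ is a non-zero element of $\MM$.
\end{proposition}

The proof uses the following theorem of Ihara~\cite{Iha75}, much as in~\cite{Cor02,Vat03}. The curve $X(N)$ has a geometrically connected model over $k$, covering $X_0(N)_k$, on which all supersingular points are rational. This model has no non-trivial connected \'etale covering in which all supersingular points split completely.

\begin{proof}
The map $\pi$ extends to the smooth models over $\Z_p$. Points of $E(\O_L)$ which are trivial modulo $p^2$ are divisible by $p$, so $\varphi$ factors through $E(\O_L/p^2)$. Hence $\Phi$ is invariant under an open subgroup. For $q\nmid Np$ the divisor $\sum_\gamma x(g\gamma)$ is $T_qx(g)$, and $T_q\infty=(q+1)\infty$. So $T_q\Phi=a_q\Phi$, and $\Phi\in\MM$.

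It remains to prove that $\Phi\ne0$. Any two supersingular curves are related by an isogeny of degree prime to $p$. So every supersingular point of $X_0(N)(\overline{k})$ is the reduction of some $x(g)$ with $g_p=1$. There are two cases.

Suppose first that $\varphi$ is non-zero on $\fE(\O_L)$. Let $\pi_1:X_1(N)\to E$ be induced by $\pi$, and let $\omega$ be a N\'eron differential. The Manin constant is prime to $p$~\cite[Corollary~4.1]{Maz78}, so $\pi_1^\ast\omega$ reduces to a non-zero cusp form of weight $2$ over $\overline{k}$. If this form vanished at all supersingular points, its quotient by the Hasse invariant would be a non-zero cusp form of weight $3-p\le0$, which is impossible. Hence $\pi_1$ is \'etale at some supersingular point $z\in X_1(N)(\overline{k})$.

Choose $g$ with $g_p=1$ such that $x(g)$ reduces to the image of $z$, and consider the points $x(g\gamma)$ for $\gamma\in\O_B^\times$. Each has a unique lift to $X_1(N)(W)$ obtained by lifting the level structure of $z$. The subgroup $(\O_L+p\O_B)^\times$ has index $p^2$ in $\O_B^\times$. So by \eqref{gross} the curves $A^\gamma$ give $p^2$ distinct deformations of $A_0$ modulo $p^2$. As $X_1(N)$ is a fine moduli scheme, we obtain $p^2$ distinct points of $X_1(N)(W/p^2)$ reducing to $z$. Since $\pi_1$ is \'etale at $z$, the points $\pi(x(g\gamma))$ take $p^2$ distinct values in one fibre of $E(\O_L/p^2)\to\rE(k)$. They therefore fill this fibre, on which $\varphi$ is not constant. So $\Phi\ne0$.

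Suppose now that $\varphi$ factors through $\rE(k)$, and assume that $\Phi=0$. Pushing out the Lang isogeny by $\varphi$ gives a geometrically connected \'etale $\Z/p$-covering of $\rE_k$, in which a point $P\in\rE(k)$ splits exactly when $\varphi(P)=0$. Let $Y\to X_0(N)_k$ be its pullback by $\pi$, and let $[Y]\in H^1(X_0(N)_{\overline{k}},\Z/p)$ be its class. We have $T_q[Y]=a_q[Y]$ for $q\nmid Np$.

The class $[Y]$ is not zero. Indeed, by optimality $J_0(N)\to E$ is surjective on $p$-adic Tate modules. It is then also surjective on their \'etale quotients, which are the maximal pro-$p$ quotients of the fundamental groups of the two special fibres over $\overline{k}$.

Since $\Phi=0$, all supersingular points split in $Y$. By Ihara's theorem $Y$ becomes trivial on $X(N)$. Over $\overline{k}$ it is therefore given by a character of the group of the covering $X(N)\to X_0(N)$, the Borel subgroup of $\SL_2(\Z/N)/\pm1$. The unipotent subgroup is an inertia group at the cusp $\infty$, so this character comes from the covering $X_1(N)\to X_0(N)$. That covering has isomorphic pullbacks under the two degeneracy maps $X_0(Nq)\to X_0(N)$. It follows that $T_q[Y]=(q+1)[Y]$. Hence $a_q\equiv q+1\pmod p$ for all $q\nmid Np$, contradicting the irreducibility of $E[p]$.
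\end{proof}

\section{Non-vanishing of character sums modulo $p$}
\label{sec:sums}

Put $K_n=K[\ell^n]$ and $G_n=\Gal(K_n/K)$. The prime $p\O_K$ splits completely in $K_n$, and our embedding identifies $K_n$ with a subfield of $L$. For a character $\chi$ of conductor $\ell^n$, with reduction $\bar\chi:G_n\to\overline{\F}_p^\times$, and a homomorphism $\varphi:E(L)\to\F_p$, put
\begin{equation*}
 \varphi_\chi=\sum_{\sigma\in G_n}\bar\chi(\sigma)\,\varphi(\sigma y_{\ell^n})\;.
\end{equation*}

\begin{theorem}\label{sums}
If $\varphi\ne0$, then $\varphi_\chi\ne0$ for all but finitely many $\chi$ of $\ell$-power conductor.
\end{theorem}

We need two lemmas and an equidistribution theorem. Let $\eta$ be the quadratic character of $\hQ^\times/\Q_{>0}^\times$ attached to $K$. We call the two fibres of $\eta\circ\nr$ the \emph{halves} of $\hB^\times$. Since $\nr(B^\times)=\Q_{>0}^\times$, class field theory shows that the half containing $g$ is $B^\times\hK^\times g\hB^1$.

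\begin{lemma}\label{noneis}
Let $\Psi\in\MM$. Each of the following conditions implies $\Psi=0$.
\begin{enumerate}
\item The restriction of $\Psi$ to one of the halves is right invariant under $\hB^1$.
\item $\Psi$ is right invariant under $\SL_2(\Q_q)\subset B_q^\times$ for some $q\ne p$.
\end{enumerate}
\end{lemma}
\begin{proof}
By strong approximation, (2) implies that $\Psi$ is invariant under $\hB^1$. So it suffices to treat (1). Let $S$ be the half in question, and let $U$ be an open subgroup fixing $\Psi$. Choose a multiple $M$ of $Dp$ such that $\nr(U)$ contains all units of $\widehat{\Z}$ congruent to $1$ modulo $M$.

Let $q\equiv1\pmod M$ be prime. The elements $\gamma$ in the definition of $T_q$ satisfy $\nr(\gamma)\in\Q_{>0}^\times\nr(U)$, so that $g\gamma\in B^\times g\hB^1U$. Hence $T_q\Psi=(q+1)\Psi$ on $S$. If $\Psi|_S\ne0$, then $a_q\equiv2\pmod p$ for almost all such $q$. By the Chebotarev theorem, $\Gal(\overline{\Q}/\Q(\mu_M))$ then acts on $E[p]$ by unipotent elements. Its fixed space is non-zero and Galois stable, so it is all of $E[p]$. Thus $\Gal(\overline{\Q}/\Q)$ acts through an abelian group and preserves the eigenlines of complex conjugation. This is a contradiction, so $\Psi|_S=0$.

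If $q$ is inert in $K$, right multiplication by $\gamma$ exchanges the halves. So $a_q\Psi=T_q\Psi$ vanishes on the other half for almost all inert $q$. If $\Psi\ne0$, we get $a_q\equiv0\pmod p$ for these $q$, whence $E[p]\cong E[p]\otimes\eta$ by the Brauer--Nesbitt theorem. This is impossible, because at a prime dividing $D$ the first representation is unramified and the second is not.
\end{proof}

Consider the group
\begin{equation*}
 G_\infty=\varprojlim G_n=\hK^\times\Big/K^\times\Big(\Z_\ell^\times\prod_{q\ne\ell}\O_{K,q}^\times\Big)\;.
\end{equation*}
We can write $G_\infty=\Delta\times\Gamma$, with $\Delta$ the finite torsion subgroup and $\Gamma\cong\Z_\ell$. For $q|D$ let $\varpi_q$ be a uniformizer of $K_q$, viewed as an idele. Its square is trivial in $G_\infty$. Let $\Delta'\subset\Delta$ be the subgroup generated by the $\varpi_q$.

\begin{lemma}\label{genus}
The $\varpi_q$, for $q|D$, form a basis of $\Delta'$ over $\Z/2$. If an idele $t$ represents an element of $\Delta$ and $t_\ell\in K^\times\Q_\ell^\times$, then it represents an element of $\Delta'$.
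\end{lemma}
\begin{proof}
Suppose that an idele $t$ with $t_\ell=1$ is trivial in $G_\infty$. Then $t=au$, with $a\in K^\times$ and $u$ a unit idele such that $u_\ell\in\Z_\ell^\times$. Looking at the component at $\ell$ we find $a\in K\cap\Q_\ell=\Q$. So the ideal of $t$ is generated by a rational number. This proves the first statement.

For the second, we may multiply $t$ by an element of $K^\times\Q_\ell^\times$ and assume that $t_\ell=1$. By what we have just seen, a power of the ideal of $t$ is generated by a rational number. So this ideal is stable under complex conjugation, and it is a rational multiple of a product of distinct ramified primes. Thus $t=au\prod\varpi_q$, over some set of primes $q|D$, with $a\in\Q^\times$ and $u$ a unit idele. As $u_\ell=a^{-1}$ lies in $\Z_\ell^\times$, the idele $au$ is trivial in $G_\infty$.
\end{proof}

The next statement is the case of~\cite[Corollary~2.10]{CV05} in which the base field is $\Q$, the algebra is definite, the set of auxiliary places is empty, and the open subgroup of the Galois group is the whole group. Its proof rests on Ratner's theorems.

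\begin{theorem}[Cornut--Vatsal]\label{cv}
Let $\TT\subset\hK^\times$ be a finite set whose components at $\ell$ are pairwise distinct modulo $K^\times\Q_\ell^\times$, and let $U\subset\hB^\times$ be a compact open subgroup. Then the following holds for all large $n$. Given $t_0\in\hK^\times$ and elements $b_\tau\in\hB^1$, for $\tau\in\TT$, there is $t\in\hK^\times$ such that
\begin{equation*}
 t\tau g_n\in B^\times\,t_0\tau g_nb_\tau\,U\qquad\text{for all }\tau\in\TT\;.
\end{equation*}
\end{theorem}

In the language of~\cite{CV05}, the $g_n$ lie in one $\ell$-isogeny class of CM points and have distinct conductors. So only finitely many of them are exceptional.

\begin{proof}[Proof of Theorem~\ref{sums}]
Let $\Phi$ be the function of Proposition~\ref{eigen}. By \eqref{cm} we have $\varphi(\sigma_ty_{\ell^n})=\Phi(tg_n)$. We regard $\bar\chi$ also as a character of $\hK^\times$. Suppose that $\chi$ has conductor $\ell^n$ and that $\varphi_\chi=0$. We derive a contradiction for $n$ large, in three steps.

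\emph{Step 1: shortening the sum.} Fix a finite field $\F\subset\overline{\F}_p$ containing $\mu_{\ell^2}$ and the values of all characters $\Delta\to\overline{\F}_p^\times$. Let $\ell^e$ be the exact power of $\ell$ dividing $\#\F^\times$. If $\zeta$ has order $\ell^j$ with $j>e$, then its minimal polynomial over $\F$ is $X^{\ell^{j-e}}-\zeta^{\ell^{j-e}}$, so its trace to $\F$ is zero.

For $n$ large, the kernel of $G_\infty\to G_{n-e}$ lies in $\Gamma$. Then $G_n=\Delta\times\Gamma_n$, with $\Gamma_n$ a cyclic $\ell$-group whose subgroup of order $\ell^e$ is $Z=\Gal(K_n/K_{n-e})$. As $\chi$ has conductor $\ell^n$ and $\ell\ne p$, the character $\bar\chi$ is faithful on $\Gamma_n$.

For every $\sigma_0\in G_n$ we have $\sum_{\sigma\in G_n}\bar\chi(\sigma)\varphi(\sigma_0\sigma y_{\ell^n})=0$. Take the trace from $\F(\bar\chi)$ to $\F$. The values of $\varphi$ lie in $\F_p$, and the degree $[\F(\bar\chi):\F]$ is a power of $\ell$. We obtain
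\begin{equation}\label{short}
 \sum_{\sigma\in\Delta\times Z}\bar\chi(\sigma)\,\varphi(\sigma_0\sigma y_{\ell^n})=0\qquad(\sigma_0\in G_n)\;.
\end{equation}

\emph{Step 2: absorbing $\Delta'\times Z$ into the function.} Let $n\ge2e$ and put $z_a=1+a\ell^{n-e}\vartheta\in K_\ell^\times$. The map $a\mapsto z_a$ induces an isomorphism $\Z/\ell^e\to Z$, so $\kappa(a)=\bar\chi(z_a)$ is a faithful character of $\Z/\ell^e$. If $\vartheta^2=c_1\vartheta-c_0$, then
\begin{equation*}
 g_n^{-1}z_ag_n=\begin{pmatrix}1+ac_1\ell^{n-e}&a\ell^{-e}\\-ac_0\ell^{2n-e}&1\end{pmatrix}
 \in\mathbf{u}(a\ell^{-e})\GL_2(\Z_\ell)\;,\qquad
 \mathbf{u}(w)=\begin{pmatrix}1&w\\0&1\end{pmatrix}\;.
\end{equation*}
Define two elements of $\MM$ by
\begin{equation*}
 \Phi'=\prod_{q|D}\bigl(1+\bar\chi(\varpi_q)R(\varpi_q)\bigr)\Phi\;,\qquad
 \Psi=\sum_{a\in\Z/\ell^e}\kappa(a)R(\mathbf{u}(a\ell^{-e}))\Phi'\;.
\end{equation*}
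Fix a set $\TT$ of ideles representing $\Delta/\Delta'$, with $1\in\TT$. By Lemma~\ref{genus}, equation \eqref{short} becomes
\begin{equation}\label{final}
 \sum_{\tau\in\TT}\bar\chi(\tau)\,\Psi(t\tau g_n)=0\qquad(t\in\hK^\times)\;.
\end{equation}

We claim that $\Psi\ne0$. Let $q|D$, and suppose that a $\GL(\Lambda_q)$-invariant element of $\MM$ is killed by $1\pm R(\varpi_q)$. It is then also invariant under $\GL(\varpi_q\Lambda_q)$. The lattices $\Lambda_q$ and $\varpi_q\Lambda_q$ are adjacent in the tree, so their stabilizers generate a group containing $\SL_2(\Q_q)$. By Lemma~\ref{noneis} the element is zero. Applying this to one prime $q$ after another gives $\Phi'\ne0$.

The function $\Phi'$ is invariant under $\GL_2(\Z_\ell)$. If $\Psi=0$, then translating by the diagonal matrices in this group shows that the sum defining $\Psi$ vanishes for every faithful $\kappa$. By Fourier inversion on $\Z/\ell^e$, the function $\Phi'$ is then invariant under $\mathbf{u}(\ell^{-1})$. This element and $\SL_2(\Z_\ell)$ generate $\SL_2(\Q_\ell)$, contradicting Lemma~\ref{noneis}. This proves the claim.

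\emph{Step 3: separating the remaining terms.} The function $\Psi$ depends only on $\kappa$ and the signs $\bar\chi(\varpi_q)$. So it belongs to a finite set independent of $n$ and $\chi$. Let $U$ be a compact open subgroup fixing all members of this set. By Lemma~\ref{genus}, Theorem~\ref{cv} applies to $\TT$ and $U$.

Let $n$ be large, let $t_0\in\hK^\times$ and let $b\in\hB^1$. Apply Theorem~\ref{cv} with $b_1=b$ and $b_\tau=1$ for $\tau\ne1$. Subtracting \eqref{final} for $t_0$ from \eqref{final} for the resulting $t$ gives
\begin{equation*}
 \Psi(t_0g_nb)=\Psi(t_0g_n)\;.
\end{equation*}
Thus $\Psi$ is invariant under $\hB^1$ on the half $B^\times\hK^\times g_n\hB^1$. By Lemma~\ref{noneis} we have $\Psi=0$, which contradicts Step~2.
\end{proof}

\section{End of the proof}
\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $\chi$ have conductor $\ell^n$ and put $y=y_{\ell^n}$. The places of $K_n$ above $p$ correspond to the embeddings $K_n\xrightarrow{\gamma}K_n\subset L$, for $\gamma\in G_n$. By Lemma~\ref{onlyp} and Corollary~\ref{factor}, the number $p^{-\nu}\pair{\sigma y,y}_{K_n}$ lies in $\Z_p$, and
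\begin{equation*}
 p^{-\nu}\pair{\sigma y,y}_{K_n}\equiv\sum_{\gamma\in G_n}\bigl(r(\gamma\sigma y)s(\gamma y)+s(\gamma\sigma y)r(\gamma y)\bigr)\pmod p\;.
\end{equation*}
Multiply by $\chi(\sigma)=\chi(\gamma\sigma)\chi(\gamma)^{-1}$ and sum over $\sigma$. We find that $p^{-\nu}h(\chi)$ is integral, and that its image in $\overline{\F}_p$ is
\begin{equation}\label{lead}
 r_\chi s_{\chi^{-1}}+s_\chi r_{\chi^{-1}}\;.
\end{equation}

We must check that these two terms do not cancel. The automorphism $\Fr$ preserves $K_n$ and is non-trivial on $K$, so $\Fr\sigma=\sigma^{-1}\Fr$ for $\sigma\in G_n$. Complex conjugation takes $x_{\ell^n}$ to a $G_n$-conjugate of $w_Nx_{\ell^n}$, where $w_N$ is the Fricke involution~\cite[\S5]{Gro84}. Also $\pi\circ w_N=\epsilon\pi+\pi(0)$ for some sign $\epsilon$. Hence
\begin{equation*}
 \Fr y=\epsilon\sigma_0y+\pi(0)
\end{equation*}
for some $\sigma_0\in G_n$. Let $\varphi$ be either $r$ or $s$. It kills $\pi(0)$, whose order is prime to $p$, and it satisfies $\varphi\circ\Fr=\delta\varphi$. Therefore
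\begin{equation*}
 \delta\varphi_\chi=\sum_\sigma\bar\chi(\sigma)\varphi(\sigma^{-1}\Fr y)
 =\epsilon\sum_\sigma\bar\chi(\sigma)\varphi(\sigma^{-1}\sigma_0y)
 =\epsilon\bar\chi(\sigma_0)\varphi_{\chi^{-1}}\;.
\end{equation*}
The sign $\delta$ is the same for $r$ and $s$. So the two terms of \eqref{lead} are equal, and their sum is $2r_\chi s_{\chi^{-1}}$. As $p$ is odd, Theorem~\ref{sums} shows that this is non-zero for all but finitely many $\chi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Choose $n_0$ such that $h(\chi)\ne0$ whenever $\chi$ has conductor $\ell^n$ with $n\ge n_0$. This set of characters is stable under inversion and under conjugation over $\Q$, and $y_\chi\ne0$ for each of its members.

We use the extension of Kolyvagin's theorem due to Bertolini and Darmon~\cite{BD90} and to Nekov\'a\v r~\cite{Nek07}. It says that if $E$ has no complex multiplication and $y_\chi\ne0$, then $y_\chi$ spans its eigenspace in $E(K_n)\otimes\overline{\Q}_p$, and the Tate--Shafarevich group of $E_\chi/K$ is finite.

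By Galois invariance, the height pairing is the orthogonal sum of its restrictions to the sums of the $\chi$- and $\chi^{-1}$-eigenspaces. By \eqref{proj}, enlarging the field multiplies each restriction by the degree. For characters of conductor at least $\ell^{n_0}$ the eigenspaces are lines, and they pair non-trivially. The remaining eigenspaces lie in $E(K_{n_0})\otimes\overline{\Q}_p$. This proves (1). It also proves (2), because heights are compatible with Weil restriction and with isogenies.

The $p$-adic $L$-function in (3) vanishes at the centre, because the sign of the complex functional equation is $-1$. The $p$-adic Gross--Zagier formula at non-split primes (\cite[Theorem~B]{Dis23}, extended to all non-exceptional characters in~\cite[Theorem~B]{Dis22}) expresses $h(\chi)$ as a multiple of its central derivative. No character is exceptional at a prime of good reduction. So the derivative is not zero.

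Finally, Schneider~\cite[Theorem~$2'$]{Sch85} proved the following for an abelian variety with good ordinary reduction above an odd prime $p$. If the $p$-primary part of its Tate--Shafarevich group is finite and its height pairing is non-degenerate, then its Selmer group over the cyclotomic $\Z_p$-extension is cotorsion. This applies to $E_\chi$, which has good ordinary reduction at $p$ because $K_n/K$ is unramified there.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
We interpolate the heights as in~\cite{PR87}. Let $\chi$ have conductor $c=\ell^n>1$, with $h(\chi)\ne0$. Put $H_j=K[cp^j]$ and $P_j=y_{cp^j}$. As $p$ is inert in $K$, the norm relations for Heegner points are
\begin{equation*}
 \Tr_{H_1/H_0}P_1=a_pP_0\;,\qquad\Tr_{H_{j+1}/H_j}P_{j+1}=a_pP_j-P_{j-1}\quad(j\ge1)\;,
\end{equation*}
where the degrees are $p+1$ and $p$ respectively. Let $\alpha$ be the unit root of $X^2-a_pX+p$. For $j\ge1$ the elements
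\begin{equation*}
 Q_j=\alpha^{-j}(P_j-\alpha^{-1}P_{j-1})\in E(H_j)\otimes\Z_p
\end{equation*}
are compatible under traces, and $\Tr_{H_1/H_0}Q_1=(1-\alpha^{-2})P_0$. By \eqref{proj}, the elements
\begin{equation*}
 \theta_j=\sum_{\sigma\in\Gal(H_j/K)}\pair{\sigma Q_j,Q_j}_{H_j}\,\sigma
\end{equation*}
are compatible under the projections of group rings.

The places above $p$ are totally ramified in $H_j/H_0$, so they all have residue field $k$. Hence $m^2\beta_v=0$ at each of them. By Lemma~\ref{onlyp} the coefficients of $\theta_j$ lie in $p^{-1}\Z_p$. So the $\theta_j$ define a bounded measure $\theta$ on $\varprojlim\Gal(H_j/K)$.

The function $\xi\mapsto\int\chi\xi\,d\theta$ is therefore given by a power series with bounded coefficients in a finite extension of $\Q_p$. Its value at $\xi=1$ is $(1-\alpha^{-2})^2h(\chi)$. This is not zero, since $\alpha$ has complex absolute value $\sqrt p$. By the Weierstrass preparation theorem, the function has only finitely many zeros.

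For all but finitely many $\xi$ of finite order, the conductor of $\chi\xi$ is $cp^j$ with $j\ge1$. In that case the $(\chi\xi)^{\pm1}$-components of $P_{j-1}$ vanish, and the value of the function at $\xi$ is $\alpha^{-2j}h(\chi\xi)$. The corollary follows.
\end{proof}

\end{document}
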